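\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{nonexample}[thm]{Non-example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}

\title[Hypergraph removal with logarithmic height]{Hypergraph removal with \\ Ackermann bounds of logarithmic height}
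\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the removal lemma for an $r$-uniform hypergraph $F$ holds with $1/\delta=A_r(O(\log(1/\epsilon)))$, where $A_r$ is the $r$-th function of the Ackermann hierarchy. This extends Fox's bound for graphs to every uniformity and confirms a prediction of Moshkovitz and Shapira. In earlier bounds for $r\geq3$, the argument of $A_r$ was at least polynomial in $1/\epsilon$. The level $r$ can moreover be lowered to a parameter that depends only on how the edges of $F$ overlap. The proof is self-contained.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A removal lemma says that a large structure with few copies of some pattern is close to one with no copies at all. The first example is the triangle removal lemma of Ruzsa and Szemer\'edi \cite{RS78}; the survey \cite{CF13} describes many others. The \emph{hypergraph removal lemma} was asked for by Erd\H{o}s, Frankl, and R\"odl \cite{EFR86}, and proved by Gowers \cite{Go07} and independently by Nagle, R\"odl, Schacht, and Skokan \cite{NRS06,RS04,RS06}, following work of Frankl and R\"odl \cite{FR02}. It concerns $r$-uniform hypergraphs, or \emph{$r$-graphs}, and reads as follows.
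\begin{quote}
For every $r$-graph $F$ and every $\epsilon>0$ there is $\delta>0$ such that an $n$-vertex $r$-graph with at most $\delta n^{v(F)}$ copies of $F$ can be made $F$-free by deleting at most $\epsilon n^r$ edges.
\end{quote}

Much of the arithmetic theory rests on this statement. It implies the multidimensional Szemer\'edi theorem \cite{So04,Go07}. Kr\'al'--Serra--Vena \cite{KSV12} and Shapira \cite{S10} used it to extend Green's arithmetic removal lemma \cite{Gr05} from one equation to arbitrary linear systems. Its induced form is the model for the induced arithmetic removal lemmas of Fox, Tidor, and Zhao \cite{FTZ22} and of Tidor and Zhao \cite{TZ22}. In property testing, $1/\delta$ controls the number of queries needed to test $F$-freeness. The dependence of $\delta$ on $\epsilon$ is therefore one of the main quantitative questions of the subject.

For graphs, Szemer\'edi's regularity lemma bounds $1/\delta$ by a tower of twos whose height is polynomial in $1/\epsilon$. Fox \cite{F11} reduced the height to $O(\log(1/\epsilon))$, and other proofs of his bound were given by Conlon and Fox \cite{CF13} and by Moshkovitz and Shapira \cite{MS19a}. For $r$-graphs, the quantitative proofs \cite{Go07,NRS06,RS06,T06} go through hypergraph regularity, and Moshkovitz and Shapira \cite{MS19b} showed that regular partitions of $r$-graphs can be as large as the $r$-th Ackermann function $A_r$. They observed that the known bounds for $r$-graph removal are at least $A_r(\operatorname{poly}(1/\epsilon))$, and predicted that a bound of the form $A_r(O(\log(1/\epsilon)))$ should be attainable, as it is for $r=2$.

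In this paper we prove that bound. The top level of the hypergraph is handled by an entropy increment for a random copy of $F$, and the hypergraph itself is never given a regular partition in the usual sense. We prove upper bounds only. In particular, we do not decide whether the level $r$ can be lowered for the simplex $K^{(r)}_{r+1}$, even for $r=2$.

The rest of this section sets up the statement. Section~\ref{sec:strategy} recalls the argument for graphs and explains what has to change for hypergraphs. Section~\ref{sec:main} deduces the main theorem from two propositions, whose proofs occupy Sections~\ref{sec:weak} and~\ref{sec:balanced}. Section~\ref{sec:extensions} contains an arithmetic version and a version that preserves marginals.

\subsection{The Ackermann hierarchy}

For a positive integer $x$, let
\[
A_1(x)=2^x\qquad\text{and}\qquad A_{d+1}(x)=A_d^{(x)}(1),
\]
where $A^{(j)}$ denotes the $j$-fold iterate of $A$. Thus $A_2$ is the tower function and $A_3$ is the wowzer function. Non-integer arguments are rounded up. In the expression $A_d(x)$ we call $d$ the \emph{level} and $x$ the \emph{height}. Logarithms are natural unless a base is shown.

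Each $A_d$ is increasing, and induction on $d$ gives $A_d(x)\geq2^x$. For an integer $y\geq2$ it follows that $y\leq A_d^{(\lceil\log_2y\rceil)}(1)$, and hence that
\begin{equation}
\label{eq:iterate}
A_d^{(j)}(y)\leq A_{d+1}\bigl(j+\lceil\log_2y\rceil\bigr).
\end{equation}

\subsection{Depth}

The level in our bound is governed by the overlaps between edges, not by their size.

\begin{defn}
\label{def:depth}
Let $\cE$ be a family of non-empty finite sets, called \emph{edges}, none of which contains another. A \emph{face} is a non-empty set that is the intersection of two or more distinct edges. The \emph{rank} of a face $f$ is the largest $s$ for which there is a chain of faces $f_1\subsetneq\dots\subsetneq f_s=f$. The \emph{depth} of $\cE$ is one more than the largest rank of a face, or $1$ if there are no faces.
\end{defn}

\begin{example}
A face of an $r$-graph has at most $r-1$ vertices, so every $r$-graph has depth at most $r$. The simplex $K_{r+1}^{(r)}$ has depth exactly $r$.
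\end{example}

\begin{example}
If any two edges share at most $s$ vertices, then the depth is at most $s+1$, whatever the uniformity. In particular, linear hypergraphs have depth at most $2$.
\end{example}

Our main result is the following.

\begin{thm}[Hypergraph removal with logarithmic height]
\label{thm:main}
Let $r,d\geq2$, and let $F$ be an $r$-graph with $m\geq1$ edges and depth at most $d$. For all sufficiently small $\epsilon>0$, the following holds with
\[
1/\delta=A_d\bigl(100\,m\log(1/\epsilon)\bigr).
\]
Every $n$-vertex $r$-graph with at most $\delta n^{v(F)}$ copies of $F$ can be made $F$-free by deleting at most $\epsilon n^r$ edges. In particular, one may always take $d=r$.
\end{thm}

\begin{rem}
For $r=2$ this is Fox's theorem. For linear hypergraphs it gives a tower of logarithmic height in every uniformity; that a tower of polynomial height suffices for them follows from the work of Kohayakawa, Nagle, R\"odl, and Schacht \cite{KNRS10}. The bound is polynomial when $F$ is $r$-partite, and Gishboliner and Shapira \cite{GS25} showed that it is polynomial for no other $F$.
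\end{rem}

The theorem improves the upper bound in the hypergraph form of the Ruzsa--Szemer\'edi problem. Let $\alpha_r(n)$ be the largest integer $x$ with $A_r(x)\leq n$.

\begin{cor}
\label{cor:rs}
Let $F$ be an $r$-graph with $m\geq1$ edges and more than $r$ vertices, and let $n$ be large. If every edge of an $n$-vertex $r$-graph $G$ lies in exactly one copy of $F$, then $G$ has at most $m\,e^{-\alpha_r(n)/(100m)}\,n^r$ edges.
\end{cor}

\begin{proof}
Put $\epsilon=e^{-\alpha_r(n)/(100m)}$, so that $\delta\geq1/n$ in Theorem~\ref{thm:main} with $d=r$. There are $e(G)/m\leq n^r\leq\delta n^{v(F)}$ copies of $F$, so some set of at most $\epsilon n^r$ edges meets all of them. The copies are edge-disjoint, so $e(G)/m\leq\epsilon n^r$.
\end{proof}

\section{Proof strategy}
\label{sec:strategy}

The classical proof of a removal lemma deletes all edges in irregular parts of a partition. These parts must have total measure below $\epsilon$, so the refinement process has to continue until the gain in mean square density is polynomially small in $\epsilon$. That is why the height is polynomial in $1/\epsilon$.

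Fox's idea \cite{F11} is to pass to a large family of edge-disjoint copies of $F$, and to measure progress by entropy. The entropy is $O(\log(1/\epsilon))$, and it is enough to continue until the gain drops below a constant. Here is a probabilistic account, close to the one in \cite{CF13}. Suppose that the graph $G$ is $\epsilon$-far from being $F$-free, where $F$ has vertex set $[k]$.

\smallskip
\noindent\textbf{Strategy for graphs:}
\begin{enumerate}
\item \textbf{Choose a random copy.} Let $a=(a_1,\dots,a_k)$ be a random member of a maximal family of edge-disjoint copies of $F$. For every edge $e$ of $F$, the pair $a_e$ has a density $w_e=O(1/\epsilon)$ with respect to the uniform measure.
\item \textbf{Refine.} Find a vertex partition $\sigma$ and a refinement $\pi$ such that $\pi$ is weakly regular for each $w_e$, with error much smaller than the parts of $\sigma$, and such that passing from $\sigma$ to $\pi$ gains only a small constant amount of entropy. This takes $O(\log(1/\epsilon))$ rounds.
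\item \textbf{Resample.} Replace each $a_i$ by an independent uniform vertex $x_i$ from the same part of $\sigma$.
\end{enumerate}
The pair $x_e$ is distributed according to the average of $w_e$ over $\sigma$. Since little entropy is gained, it is unlikely to land where the average of $w_e$ over $\pi$ is small. So the averages over $\pi$ contain many copies of $F$, and weak regularity transfers these copies to $G$.

For an $r$-graph, weak regularity produces partitions of the $(r-1)$-tuples. The natural attempt is therefore the following.

\smallskip
\noindent\textbf{(Insufficient) strategy for hypergraphs:}
\begin{enumerate}
\item \textbf{Choose a random copy} and \textbf{refine} as before, with labels on $(r-1)$-tuples in place of a vertex partition.
\item \textbf{Resample.} Replace $a$ by a uniform $k$-tuple $x$ whose $(r-1)$-tuples have the same labels as those of $a$.
\end{enumerate}
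Two things go wrong. The set from which $x$ is drawn, which we call a \emph{cell}, is no longer a product and can be extremely small. Also, labels outside an edge $e$ now influence the distribution of $x_e$, so the entropy on $e$ no longer tells us where $x_e$ lands.

Both defects involve only the labels, which live one level below the hypergraph. We can therefore repair them wastefully, by a regularity argument with tiny parameters. This costs a bounded number of applications of $A_{r-1}$, and so adds only a constant to the height in each round.

\smallskip
\noindent\textbf{(Revised) strategy for hypergraphs:}
\begin{enumerate}
\item \textbf{Choose a random copy} as before.
\item \textbf{Balance.} Refine the labels so that the cell of $a$ is usually not too small, and usually projects almost uniformly onto each edge.
\item \textbf{Refine.} Apply weak regularity to the densities $w_e$, with error much smaller than these cells. If this gains a constant amount of entropy, return to the previous step.
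\item \textbf{Resample} $a$ inside its balanced cell.
\end{enumerate}
Exceptional cells cause no harm, because the bound on the densities $w_e$ lets $a$ avoid every sufficiently small exceptional set of edges or faces.

The balancing step is a form of the regularity and counting lemmas for complexes in \cite{Go07,NRS06,RS04}. Our proof of it follows Tao's scheme of coarse and fine approximations \cite{T06}. We include it in full because we need to track its level and to work with an arbitrary family of faces. The new point is the way it is combined with the entropy increment.

\section{Proof of main theorem}
\label{sec:main}

Throughout Sections~\ref{sec:main}--\ref{sec:balanced} we fix a family $\cE$ of $m\geq1$ non-empty subsets of $[k]$, none containing another, and write $\cF$ for its set of faces. Note that $m\leq2^k$ and $\abs{\cF}\leq2^k$. The word \emph{large} means large in terms of $k$ alone.

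Let $V_1,\dots,V_k$ be non-empty finite sets. For $g\subseteq[k]$ write $V_g=\prod_{i\in g}V_i$, and put $V=V_{[k]}$. We write $x_g$ for the projection of $x\in V$ to $V_g$, and regard functions on $V_g$ as functions on $V$. The uniform probability measure on $V$ is $\lambda$. The symbol $\E$ and all $L^p$ norms refer to $\lambda$ unless stated otherwise. For a probability measure $\mu$ on $V$, the \emph{marginal density} of $\mu$ on $g$ is
\[
w_g(x)=\abs{V_g}\cdot\mu(\{a\in V:a_g=x_g\}).
\]

We deduce Theorem~\ref{thm:main} from the following statement.

\begin{thm}
\label{thm:spread}
Let $d\geq2$, suppose that $\cE$ has depth at most $d$, and let $K$ be a large integer. If $\mu$ is a probability measure on $V$ with $w_e\leq K$ for every $e\in\cE$, then
\[
\lambda\bigl(\{x\in V:w_e(x)>0\text{ for every }e\in\cE\}\bigr)\geq\frac1{A_d(60\,m\log K)}.
\]
\end{thm}

The proof uses two tools, which are stated in the following language.

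\begin{defn}
An \emph{$s$-labeling} $\pi$ consists of a function $\pi_f$ on $V_f$ for each face $f$ of rank at most $s$. Its \emph{size} $\abs\pi$ is the product over $f$ of the number of values taken by $\pi_f$. An $s$-labeling $\sigma$ \emph{refines} $\pi$ if each $\pi_f$ is a function of $\sigma_f$. For $g\subseteq[k]$ and $a\in V$, let
\[
C_g^\pi(a)=\{x\in V:\pi_f(x_f)=\pi_f(a_f)\text{ for all faces }f\subseteq g\text{ of rank at most }s\}.
\]
We call $C^\pi(a):=C_{[k]}^\pi(a)$ the \emph{cell} of $a$. If $C=C^\pi(a)$, we abbreviate $C_g^\pi(a)$ to $C_g$. For a function $\phi$ on $V_g$, we write $\phi^\pi(a)$ for the average of $\phi$ over $C_g^\pi(a)$.
\end{defn}

Thus $\phi^\pi$ is a conditional expectation, and it is again a function on $V_g$.

\begin{defn}
Let $g\in\cE\cup\cF$. The \emph{cut norm} of a real function $\phi$ on $V_g$ is
\[
\norm\phi_\square=\max\Bigl|\E\Bigl[\phi\prod_{f\in\cF,\ f\subsetneq g}\psi_f\Bigr]\Bigr|,
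\]
where the maximum is over all functions $\psi_f\colon V_f\to[0,1]$.
\end{defn}

\begin{lemma}
\label{lem:cut}
Let $g\in\cE\cup\cF$ and let $\phi$ be a real function on $V_g$. Let $\Psi$ be a product of functions with values in $[0,1]$, each defined on $V_{g'}$ for some $g'\in\cE\cup\cF\cup\{\emptyset\}$ that does not contain $g$. Then $\abs{\E[\phi\Psi]}\leq\norm\phi_\square$.
\end{lemma}

\begin{proof}
Fix the coordinates outside $g$. Each factor of $\Psi$ becomes a function on $V_{g\cap g'}$, and $g\cap g'$ is either empty or a face properly contained in $g$. So the average over $x_g$ is at most $\norm\phi_\square$ in absolute value. Now average over the remaining coordinates.
\end{proof}

The first tool is the weak regularity lemma of Frieze and Kannan \cite{FK99}, in the form that we need. It is proved in Section~\ref{sec:weak}.

\begin{prop}[Weak regularity]
\label{prop:weak}
Let $\sigma$ be an $s$-labeling and let $\alpha>0$. For $1\leq i\leq q$, let $\phi_i\colon V_{g_i}\to[0,1]$, where $g_i\in\cE\cup\cF$ and every face properly contained in $g_i$ has rank at most $s$. Then $\sigma$ has a refinement $\pi$ such that
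\[
\abs\pi\leq2^{2^kq/\alpha^2}\abs\sigma\qquad\text{and}\qquad\norm{\phi_i-\phi_i^\pi}_\square\leq\alpha\quad\text{for all }i.
\]
\end{prop}

For a non-empty set $C\subseteq V$, let $u_C=1_C/\lambda(C)$ be the density of the uniform measure on $C$. Let $M_g$ be the operator that averages a function over the coordinates outside $g$. It does not increase $L^1$ norms.

\begin{defn}
A cell $C$ is \emph{$\eta$-balanced} if $\norm{M_gu_C-u_{C_g}}_1\leq\eta$ for every $g\in\cE\cup\cF$.
\end{defn}

In words, a uniform element of a balanced cell looks, on each edge or face $g$, as if only the labels inside $g$ had been prescribed.

\begin{nonexample}
Let $\cE$ consist of the four triples in $[4]$. Put $\pi_{\{1,4\}}(x_1,x_4)=x_1$, and let all other labels be constant. A cell $C$ fixes the first coordinate, while $C_{\{1,2,3\}}=V$. So no cell is $1/2$-balanced when $\abs{V_1}\geq2$. Adding the label $\pi_{\{1\}}(x_1)=x_1$ makes every cell $0$-balanced.
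\end{nonexample}

The second tool carries out the balancing step. It is proved in Section~\ref{sec:balanced}.

\begin{prop}[Balanced cells]
\label{prop:balanced}
Let $s\geq1$, let $y$ be a large integer, and put $B=A_s(A_s(y))$. Let $\mu$ be a probability measure on $V$ with $w_f\leq y$ for every face $f$. Then every $s$-labeling $\pi$ with $\abs\pi\leq y$ has a refinement $\sigma$ with $\abs\sigma\leq B$ such that, with probability at least $1-1/y$ over $a\sim\mu$,
\begin{enumerate}
\item $\lambda(C^\sigma(a))\geq1/B$;
\item $C^\sigma(a)$ is $(1/y)$-balanced.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:spread}]
Every face lies in an edge, so $w_f\leq K$ for all faces $f$. All labelings in this proof are $(d-1)$-labelings, so they label every face.

\smallskip
\noindent\emph{Entropy.} For a labeling $\pi$, define
\[
\Phi(\pi)=\sum_{e\in\cE}\E[w_e^\pi\log w_e^\pi],
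\]
with $0\log0=0$. Each $w_e^\pi$ has mean $1$ and takes values in $[0,K]$, so $0\leq\Phi(\pi)\leq m\log K$. Let $h(t)=t\log t-t+1\geq0$. If $\pi$ refines $\sigma$, then $w_e^\sigma$ is a conditional expectation of $w_e^\pi$, and therefore
\[
\Phi(\pi)-\Phi(\sigma)=\sum_{e\in\cE}\E\bigl[w_e^\sigma\,h(w_e^\pi/w_e^\sigma)\bigr].
\]
Here the integrand is taken to be $0$ where $w_e^\sigma=0$; at such points $w_e^\pi=0$ as well. In particular, refining does not decrease $\Phi$. On $[0,1/2]$ we have $h\geq(1-\log2)/2>1/7$. Writing $Z_e=\{x:w_e^\pi(x)<w_e^\sigma(x)/2\}$, we obtain
\begin{equation}
\label{eq:entropy}
\sum_{e\in\cE}\E[w_e^\sigma1_{Z_e}]\leq7\bigl(\Phi(\pi)-\Phi(\sigma)\bigr).
\end{equation}

\smallskip
\noindent\emph{Balancing and refining.} Define integers by
\[
z_0=K,\qquad B_j=A_{d-1}(A_{d-1}(z_j)),\qquad z_{j+1}=A_{d-1}(A_{d-1}(B_j))\geq2^{2^{B_j}}.
\]
Let $\pi_0$ be the constant labeling. Suppose that $\pi_j$ has been constructed and that $\abs{\pi_j}\leq z_j$. Apply Proposition~\ref{prop:balanced} with $y=z_j$ to obtain a refinement $\sigma_j$ of $\pi_j$. Then apply Proposition~\ref{prop:weak} to $\sigma_j$ and the functions $w_e/K$, with $\alpha=B_j^{-2}$, to obtain a refinement $\pi_{j+1}$. Since $B_j\geq K$ is large,
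\[
\abs{\pi_{j+1}}\leq2^{2^kmB_j^4}B_j\leq2^{2^{B_j}}\leq z_{j+1},
\]
so the construction can continue.

Let $J=\lceil14m\log K\rceil$. Since $\Phi$ is non-decreasing along the sequence $\pi_0,\sigma_0,\pi_1,\sigma_1,\dots$, some $j<J$ satisfies $\Phi(\pi_{j+1})-\Phi(\sigma_j)\leq1/14$. Fix this $j$, and write $\sigma=\sigma_j$, $\pi=\pi_{j+1}$, and $B=B_j$. By \eqref{eq:entropy},
\begin{equation}
\label{eq:half}
\sum_{e\in\cE}\E[w_e^\sigma1_{Z_e}]\leq\frac12.
\end{equation}

\smallskip
\noindent\emph{Resampling.} Choose $a\sim\mu$, and then choose $x$ uniformly from $C^\sigma(a)$. Call $a$ \emph{good} if its cell has measure at least $1/B$, its cell is $(1/K)$-balanced, and $w_e^\sigma(a)\geq1/(10m)$ for all $e\in\cE$. For each $e$, the last condition fails with probability
\[
\E\bigl[w_e1_{\{w_e^\sigma<1/(10m)\}}\bigr]=\E\bigl[w_e^\sigma1_{\{w_e^\sigma<1/(10m)\}}\bigr]\leq\frac1{10m}.
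\]
Hence $a$ is good with probability at least $9/10-1/K$.

Fix $e\in\cE$. The set $Z_e$ depends only on the coordinates in $e$. So for a good $a$, balancedness shows that the conditional probability of $x\in Z_e$ is at most $\E[u_{C_e^\sigma(a)}1_{Z_e}]+1/K$. For any $x'\in V$, the average of $u_{C_e^\sigma(a)}(x')$ over $a\sim\mu$ equals
\[
\frac{\mu(C_e^\sigma(x'))}{\lambda(C_e^\sigma(x'))}=w_e^\sigma(x').
\]
It follows that
\[
\Pr(a\text{ is good and }x\in Z_e)\leq\E[w_e^\sigma1_{Z_e}]+1/K.
\]
By \eqref{eq:half}, with probability at least $9/10-1/2-(m+1)/K\geq1/4$, the point $a$ is good and $x$ lies in no $Z_e$. In this event $w_e^\pi(x)\geq w_e^\sigma(x)/2=w_e^\sigma(a)/2$ for every $e$, so $x$ belongs to
\[
S=\{x'\in V:w_e^\pi(x')\geq1/(20m)\text{ for all }e\in\cE\}.
\]
On the other hand, given a good $a$, the probability that $x\in S$ is at most $B\lambda(S)$. Thus $\lambda(S)\geq1/(4B)$, and
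\begin{equation}
\label{eq:reduced-count}
\E\prod_{e\in\cE}w_e^\pi\geq\frac cB,\qquad\text{where }c=\frac1{4(20m)^m}.
\end{equation}

\smallskip
\noindent\emph{Counting.} Replace the factors $w_e^\pi$ in \eqref{eq:reduced-count} by $w_e$, one at a time. All of these functions take values in $[0,K]$, no edge contains another, and $\norm{w_e-w_e^\pi}_\square\leq K/B^2$. By Lemma~\ref{lem:cut}, each replacement changes the average by at most $K^m/B^2$. Since $B\geq2^K$ and $K$ is large,
\[
\E\prod_{e\in\cE}w_e\geq\frac cB-\frac{mK^m}{B^2}\geq\frac c{2B}.
\]
The product is at most $K^m$, so it is positive on a set of measure at least $c/(2BK^m)\geq B^{-2}\geq1/z_J$. Finally, \eqref{eq:iterate} gives
\[
z_J=A_{d-1}^{(4J)}(K)\leq A_d\bigl(4J+\lceil\log_2K\rceil\bigr)\leq A_d(60\,m\log K).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $F$ have vertex set $[k]$ and edge set $\cE$. Let $G$ be an $n$-vertex $r$-graph that cannot be made $F$-free by deleting at most $\epsilon n^r$ edges. We show that $G$ has more than $\delta n^k$ copies of $F$.

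Take a maximal family of edge-disjoint copies of $F$ in $G$. Deleting all of their edges makes $G$ free of $F$, so the family has more than $\epsilon n^r/m$ members. Fix an embedding of $F$ onto each member. Put $V_i=V(G)$ for all $i$, and let $\mu$ be the uniform measure on these embeddings, viewed as points of $V$. For $e\in\cE$, distinct embeddings have distinct restrictions to $e$, so $w_e\leq K:=\lceil m/\epsilon\rceil$. Moreover, $w_e(x)>0$ only if the entries of $x_e$ form an edge of $G$. By Theorem~\ref{thm:spread}, there are at least $n^k/B$ homomorphisms from $F$ to $G$, where $B=A_d(60m\log K)$.

At most $k^2n^{k-1}$ of these are not injective. So if $n\geq2k^2B$, then $G$ has at least $n^k/(2B\,k!)$ copies of $F$. If $n<2k^2B$, then $G$ still has at least one copy. In both cases it has more than $n^k/(2k^2B)^k$ copies. For small $\epsilon$,
\[
(2k^2B)^k\leq2^B\leq A_d(60\,m\log K+1)\leq A_d\bigl(100\,m\log(1/\epsilon)\bigr)=1/\delta.\qedhere
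\]
\end{proof}

\section{Proof of Proposition~\ref{prop:weak}: weak regularity}
\label{sec:weak}

For functions $\phi_1,\dots,\phi_q$ as in the proposition, the \emph{energy} of a labeling $\pi$ is
\[
\operatorname{En}(\pi)=\sum_{i=1}^q\norm{\phi_i^\pi}_2^2\in[0,q].
\]
Conditional expectations are orthogonal projections. So if $\pi'$ refines $\pi$, then
\begin{equation}
\label{eq:pythagoras}
\operatorname{En}(\pi')-\operatorname{En}(\pi)=\sum_{i=1}^q\norm{\phi_i^{\pi'}-\phi_i^\pi}_2^2.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:weak}]
Start with $\pi=\sigma$, and suppose that $\norm{\phi_i-\phi_i^\pi}_\square>\alpha$ for some $i$. The average in the definition of the cut norm is linear in each $\psi_f$, so the maximum is attained by functions $\psi_f$ with values in $\{0,1\}$. Let $\Psi$ be their product. The faces $f$ involved have rank at most $s$, so we may form an $s$-labeling $\pi'$ by replacing $\pi_f$ with $(\pi_f,\psi_f)$ for each of them. Then $\abs{\pi'}\leq2^{2^k}\abs\pi$, and $\Psi$ is constant on each set $C_{g_i}^{\pi'}(a)$. Hence
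\[
\alpha<\abs{\E[(\phi_i-\phi_i^\pi)\Psi]}=\bigl|\E[(\phi_i^{\pi'}-\phi_i^\pi)\Psi]\bigr|\leq\norm{\phi_i^{\pi'}-\phi_i^\pi}_2.
\]
By \eqref{eq:pythagoras}, replacing $\pi$ with $\pi'$ raises the energy by more than $\alpha^2$. This can happen at most $q/\alpha^2$ times.
\end{proof}

\section{Proof of Proposition~\ref{prop:balanced}: balanced cells}
\label{sec:balanced}

We use induction on $s$. The first lemma shows that a balanced cell stays balanced when we impose labels of the next rank, provided that these labels are quasirandom on the cell. The error in the quasirandomness has two parts. One is small on average over the cell, by an amount that does not depend on the measure of the cell. The other has cut norm much smaller than that measure.

\begin{lemma}
\label{lem:count}
Let $s\geq2$, and let $\cS$ be the set of faces of rank exactly $s$. Let $0<\theta\leq1$, $\gamma>0$, and $B\geq1$. Put $D=\theta^{-2^k}$ and $\kappa=2^{k+2}D\gamma$, and assume that $\kappa\leq1/4$.

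Let $C$ be a $\gamma$-balanced cell of an $(s-1)$-labeling, with $\lambda(C)\geq1/B$. For each $f\in\cS$, let $H_f\subseteq V$ be a set depending only on the coordinates in $f$, and suppose that
\[
1_{H_f}=p_f+b_f+c_f\qquad\text{on }C_f,
\]
where $p_f\in[\theta,1]$ is a constant, and $b_f,c_f$ are functions on $V_f$ satisfying
\[
\norm{b_f}_\infty\leq1,\qquad\E\bigl[\abs{b_f}u_{C_f}\bigr]\leq\gamma,\qquad\norm{c_f}_\square\leq\gamma/B.
\]
Define $C^+=C\cap\bigcap_{f\in\cS}H_f$ and $C_g^+=C_g\cap\bigcap_{f\in\cS,\,f\subseteq g}H_f$. Then $\lambda(C^+)\geq1/(2DB)$, and
\[
\bigl\|M_gu_{C^+}-u_{C_g^+}\bigr\|_1\leq5\kappa\qquad\text{for every }g\in\cE\cup\cF.
\]
\end{lemma}

\begin{proof}
Let $\rho_f=1_{H_f}/p_f$. Any product of distinct numbers $1/p_f$ is at most $D$. Define
\[
P=u_C\prod_{f\in\cS}\rho_f\qquad\text{and}\qquad P_g=u_{C_g}\prod_{f\in\cS,\ f\subseteq g}\rho_f.
\]
We claim that for every $g\in\cE\cup\cF\cup\{\emptyset\}$ and every $\psi\colon V_g\to[0,1]$,
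\begin{equation}
\label{eq:claim}
\abs{\E[\psi P]-\E[\psi P_g]}\leq\kappa.
\end{equation}

Starting from $\E[\psi P]$, remove the factors $\rho_f$ with $f\not\subseteq g$ one at a time. On $C$ we have $\rho_f-1=(b_f+c_f)/p_f$. So the change caused by removing $\rho_f$ is at most
\begin{equation}
\label{eq:two-terms}
D\,\E\bigl[\abs{b_f}u_C\bigr]+DB\,\Bigl|\E\Bigl[c_f\,\psi\,1_C\prod_{f'\in\cS'}1_{H_{f'}}\Bigr]\Bigr|,
\end{equation}
where $\cS'\subseteq\cS\setminus\{f\}$ indexes the other factors still present. Since $C$ is $\gamma$-balanced and $\abs{b_f}\leq1$,
\[
\E\bigl[\abs{b_f}u_C\bigr]=\E\bigl[\abs{b_f}M_fu_C\bigr]\leq\E\bigl[\abs{b_f}u_{C_f}\bigr]+\gamma\leq2\gamma.
\]
For the second term, $1_C$ is a product of indicator functions on faces of rank at most $s-1$, and the faces in $\cS'$ have rank $s$ and differ from $f$. None of these faces contains $f$, and neither does $g$. By Lemma~\ref{lem:cut}, the expectation in the second term has absolute value at most $\gamma/B$. Thus \eqref{eq:two-terms} is at most $3D\gamma$.

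After these removals we are left with
\[
\E\Bigl[\psi\,u_C\prod_{f\in\cS,\ f\subseteq g}\rho_f\Bigr]=\E\Bigl[\psi\,(M_gu_C)\prod_{f\in\cS,\ f\subseteq g}\rho_f\Bigr].
\]
This differs from $\E[\psi P_g]$ by at most $D\gamma$, by balancedness. (For $g=\emptyset$ both equal the constant $\psi$.) The total error is at most $(3\abs\cS+1)D\gamma\leq\kappa$, which proves \eqref{eq:claim}.

Taking $g=\emptyset$ and $\psi=1$ gives $\abs{\E P-1}\leq\kappa$. Therefore
\[
\lambda(C^+)=\lambda(C)\,(\E P)\prod_{f\in\cS}p_f\geq\frac1{2DB}.
\]
Now let $g\in\cE\cup\cF$. Taking $\psi=1$ gives $\abs{\E P_g-1}\leq2\kappa$. Taking for $\psi$ the indicator functions of the sets where $M_gP-P_g$ is positive and negative gives $\norm{M_gP-P_g}_1\leq2\kappa$. The functions $P$ and $P_g$ are positive multiples of $1_{C^+}$ and $1_{C_g^+}$, so
\[
\norm{u_{C^+}-P}_1=\abs{1-\E P}\leq\kappa\qquad\text{and}\qquad\bigl\|u_{C_g^+}-P_g\bigr\|_1=\abs{1-\E P_g}\leq2\kappa.
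\]
The triangle inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:balanced}]
We repeatedly use the following consequence of $w_f\leq y$: a set $Z$ that depends only on the coordinates in one face satisfies $\mu(Z)\leq y\lambda(Z)$. Put
\[
\theta=y^{-4},\qquad D=\theta^{-2^k},\qquad\gamma=D^{-2}.
\]

\smallskip
\noindent\emph{The case $s=1$.} We take $\sigma=\pi$. Let $f$ be a face of rank $1$ and let $g\in\cE\cup\cF$. The set $f\cap g$ is empty or a face, so $f$ is either contained in $g$ or disjoint from it. In particular, the faces of rank $1$ are pairwise disjoint. A cell is therefore defined by conditions on disjoint sets of coordinates, each lying inside or outside $g$, and so every cell is $0$-balanced.

For each face $f$ of rank $1$, the level sets of $\pi_f$ of measure less than $\theta$ have total measure at most $y\theta$. So with probability at least $1-2^ky^2\theta\geq1-1/y$, the point $a$ lies in none of them. Its cell then has measure at least $1/D\geq2^{-y}\geq1/B$.

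\smallskip
\noindent\emph{The case $s\geq2$: choosing the labeling.} Let $\cS$ be the set of faces of rank exactly $s$. For $f\in\cS$ and each value $i$ of $\pi_f$, let $\phi_{f,i}$ be the indicator function of $\{\pi_f=i\}$. There are at most $2^ky$ of these functions, and we measure energy with respect to them. Define integers by
\[
z_0=1/\gamma,\qquad B_j=A_{s-1}(A_{s-1}(z_j)),\qquad z_{j+1}=A_{s-1}(A_{s-1}(B_j))\geq2^{2^{B_j}}.
\]

Let $\tau_0$ be the $(s-1)$-labeling obtained from $\pi$ by discarding the labels of rank $s$. Suppose that $\tau_j$ is an $(s-1)$-labeling with $\abs{\tau_j}\leq z_j$. Apply the induction hypothesis with $z_j\geq y$ in place of $y$ to obtain a refinement $\tau_j'$ of size at most $B_j$. Then apply Proposition~\ref{prop:weak} to $\tau_j'$ and the functions $\phi_{f,i}$, with $\alpha=\gamma/B_j$, to obtain a refinement $\tau_{j+1}$. As $4^k\leq y\leq1/\gamma\leq B_j$, we have
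\[
\abs{\tau_{j+1}}\leq2^{4^kyB_j^2/\gamma^2}B_j\leq2^{B_j^6}B_j\leq z_{j+1},
\]
so the construction can continue.

Let $J=2^ky\gamma^{-4}$. The energy lies in $[0,2^ky]$ and does not decrease under refinement, so some $j<J$ satisfies $\operatorname{En}(\tau_{j+1})-\operatorname{En}(\tau_j')\leq\gamma^4$. Fix this $j$, and write $\tau=\tau_j'$ and $\tau^*=\tau_{j+1}$. Decompose
\[
\phi_{f,i}=\phi_{f,i}^\tau+b_{f,i}+c_{f,i},\qquad b_{f,i}=\phi_{f,i}^{\tau^*}-\phi_{f,i}^\tau,\qquad c_{f,i}=\phi_{f,i}-\phi_{f,i}^{\tau^*}.
\]
Then $\norm{b_{f,i}}_\infty\leq1$ and $\norm{c_{f,i}}_\square\leq\gamma/B_j$. By \eqref{eq:pythagoras}, also $\norm{b_{f,i}}_1\leq\norm{b_{f,i}}_2\leq\gamma^2$. Let $\sigma$ be the $s$-labeling that consists of $\tau$ together with the labels $\pi_f$ for $f\in\cS$. It refines $\pi$, and $\abs\sigma\leq yB_j$.

\smallskip
\noindent\emph{The case $s\geq2$: most cells are balanced.} Choose $a\sim\mu$, and consider the following three bad events.
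\begin{enumerate}[(i)]
\item The cell $C^\tau(a)$ has measure less than $1/B_j$ or is not $\gamma$-balanced. By the induction hypothesis, this has probability at most $1/z_j\leq\gamma$.
\item For some $(f,i)$, we have $\phi_{f,i}(a)=1$ and $\phi_{f,i}^\tau(a)<\theta$. For a fixed pair $(f,i)$, the set of such $a$ has $\lambda$-measure
\[
\E\bigl[\phi_{f,i}1_{\{\phi_{f,i}^\tau<\theta\}}\bigr]=\E\bigl[\phi_{f,i}^\tau1_{\{\phi_{f,i}^\tau<\theta\}}\bigr]\leq\theta,
\]
and it depends only on the coordinates in $f$. So this event has probability at most $2^ky^2\theta$.
\item For some $(f,i)$, the average of $\abs{b_{f,i}}$ over $C_f^\tau(a)$ exceeds $\gamma$. For a fixed pair $(f,i)$, Markov's inequality bounds the $\lambda$-measure of the set of such $a$ by $\gamma$. This set also depends only on the coordinates in $f$, so the event has probability at most $2^ky^2\gamma$.
\end{enumerate}
The three probabilities sum to at most $1/y$.

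Suppose that none of these events occurs. For $f\in\cS$, let $i=\pi_f(a_f)$ and set
\[
H_f=\{\pi_f=i\},\qquad p_f=\phi_{f,i}^\tau(a),\qquad b_f=b_{f,i},\qquad c_f=c_{f,i}.
\]
Lemma~\ref{lem:count} applies to $C=C^\tau(a)$, with $B_j$ in place of $B$ and with $\kappa=2^{k+2}/D\leq1/(5y)$. In the notation of that lemma, $C^+=C^\sigma(a)$ and $C_g^+=C_g^\sigma(a)$. Hence $C^\sigma(a)$ is $(1/y)$-balanced and has measure at least $1/(2DB_j)$.

It remains to compare the bounds. Both $yB_j$ and $2DB_j$ are at most $B_j^2\leq z_J$. The quantities $J$ and $1/\gamma$ are polynomial in $y$, with exponents depending only on $k$. So \eqref{eq:iterate} gives, for large $y$,
\[
z_J=A_{s-1}^{(4J)}(1/\gamma)\leq A_s\bigl(4J+\lceil\log_2(1/\gamma)\rceil\bigr)\leq A_s(2^y)\leq A_s(A_s(y))=B.
\]
No condition imposed on $y$ depends on $s$, so the induction is complete.
\end{proof}

\section{Extensions}
\label{sec:extensions}

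\subsection{Arithmetic removal}

The known reductions from arithmetic removal to hypergraph removal inherit the new bound. We spell this out for patterns with one dilation parameter, using the reduction of Solymosi \cite{So04} (see also Szegedy \cite{Sz10}). The result is uniform over all finite abelian groups and all coefficients.

\begin{thm}
\label{thm:arithmetic}
Let $r\geq2$, let $\epsilon>0$ be sufficiently small in terms of $r$, and put $1/\delta=A_r(100(r+1)\log(1/\epsilon))$. Let $\Gamma$ and $G$ be finite abelian groups, let $T_0,\dots,T_r\colon\Gamma\to G$ be homomorphisms, and let $S_0,\dots,S_r\subseteq G$. Call $(x,t)\in G\times\Gamma$ an \emph{instance} if $x+T_it\in S_i$ for all $i$. If there are at most $\delta\abs G\abs\Gamma$ instances, then all of them can be destroyed by deleting at most $\epsilon\abs G$ elements from each $S_i$.
\end{thm}

\begin{proof}
Take a maximal family of instances such that, for each $i$, the points $x+T_it$ are distinct. Deleting these points from $S_i$, for every $i$, destroys all instances. So it suffices to show that if the family has more than $\epsilon\abs G$ members, then there are more than $\delta\abs G\abs\Gamma$ instances.

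Choose $(x,t)$ uniformly from the family. Choose $t_0,\dots,t_r\in\Gamma$ uniformly subject to $\sum_jt_j=t$, and put $z=x+\sum_jT_jt_j$. Then
\[
y_i:=z+\sum_{j\neq i}(T_i-T_j)t_j=x+T_it\in S_i.
\]
The tuple $(t_j)_{j\neq i}$ is uniform and independent of $(x,t)$, and $y_i$ has density at most $1/\epsilon$ with respect to the uniform measure on $G$. Given $(t_j)_{j\neq i}$, the elements $y_i$ and $z$ determine each other. Hence $(z,(t_j)_{j\neq i})$ has density at most $1/\epsilon$ on $G\times\Gamma^r$.

Let $p\leq1/\epsilon$ be the density of $z$. The event $p(z)\geq1/2$ has probability at least $1/2$, so at least an $\epsilon/2$-fraction of all $z\in G$ satisfy $p(z)\geq1/2$. Conditional on such a value of $z$, the law of $(t_0,\dots,t_r)$ has marginal density at most $K=\lceil2/\epsilon\rceil$ on every set of $r$ coordinates. Apply Theorem~\ref{thm:spread} to the family of these $r+1$ sets, which has depth $r$. With $B=A_r(60(r+1)\log K)$, we find that at least a $1/B$-fraction of all tuples $(t_0,\dots,t_r)$ satisfy $y_i\in S_i$ for every $i$.

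The map $(z,t_0,\dots,t_r)\mapsto(z-\sum_jT_jt_j,\sum_jt_j)$ sends the uniform measure to the uniform measure on $G\times\Gamma$, and it sends the tuples just found to instances. So the density of instances is at least $\epsilon/(2B)$, which exceeds $\delta$ for small $\epsilon$.
\end{proof}

\begin{example}
Take $\Gamma=\Z/2N\Z$, $G=\Gamma^r$, $T_0=0$, and $T_it=te_i$, and let every $S_i$ be the same set $S\subseteq[N]^r$. The instances with $t=0$ cannot all be destroyed by fewer than $\abs S$ deletions. It follows that if $\abs S\geq\epsilon N^r$ and $N\geq A_r(O_r(\log(1/\epsilon)))$, then $S$ contains a corner $\{x,x+te_1,\dots,x+te_r\}$ with $t\neq0$.

For this one-set problem, methods other than removal can do better. Quasipolynomial bounds are known for $r=2$ \cite{JLLOS25}, and Shelah \cite{Sh26} has announced primitive recursive bounds for the density Hales--Jewett theorem. Those results do not give removal for different sets $S_i$.
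\end{example}

\subsection{Preserving the marginals}

Theorem~\ref{thm:spread} finds a large set inside the supports of the marginals of $\mu$. By duality, we can even find a measure of bounded density with almost the same marginals. The height is logarithmic in the accuracy as well.

\begin{thm}
\label{thm:marginals}
Under the hypotheses of Theorem~\ref{thm:spread}, for every $0<\eta<1$ there is a probability measure $\nu$ on $V$ whose density with respect to $\lambda$ is at most $A_d(O_m(\log(K/\eta)))$, and whose marginal densities $w_e'$ satisfy
\[
\sum_{e\in\cE}\norm{w_e'-w_e}_1\leq\eta.
\]
\end{thm}

\begin{proof}
Put $L=\lceil8m/\eta\rceil$, $p=\eta/(4mL^m)$, and $B=A_d(60m\log\lceil K/p\rceil)$. The probability measures of density at most $B$ form a compact convex set. By the minimax theorem, it suffices to show that for any functions $\psi_e\colon V_e\to[-1,1]$, some $\nu$ in this set satisfies
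\begin{equation}
\label{eq:minimax}
\sum_{e\in\cE}\Bigl(\int\psi_e\,d\nu-\int\psi_e\,d\mu\Bigr)\leq\eta.
\end{equation}

Partition $[-1,1]$ into $L$ intervals of length at most $\eta/(4m)$. The \emph{type} of $x\in V$ records, for each $e$, the interval that contains $\psi_e(x)$. Call a type \emph{popular} if it has $\mu$-probability at least $p$. The unpopular types have total probability at most $\eta/(4m)$.

Conditioning $\mu$ on a popular type gives a measure with marginal densities at most $K/p$ on the edges. A point at which all of these densities are positive has that type. So by Theorem~\ref{thm:spread}, the points of each popular type form a set of $\lambda$-measure at least $1/B$.

To sample from $\nu$, choose a popular type with probability proportional to its $\mu$-probability, and then choose a uniform point of that type. The density of $\nu$ is at most $B$. We can couple $\nu$ with $\mu$ so that the types agree with probability at least $1-\eta/(4m)$. Each term of \eqref{eq:minimax} is then at most $\eta/(4m)+2\eta/(4m)\leq\eta/m$.
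\end{proof}

\end{document}
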